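\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newcommand\ZZ{\mathbb Z}\newcommand\QQ{\mathbb Q}\newcommand\CC{\mathbb C}
\newcommand\cA{\mathscr A}\newcommand\cE{\mathscr E}\newcommand\cL{\mathscr L}
\newcommand\cM{\mathscr M}\newcommand\cN{\mathscr N}\newcommand\cO{\mathscr O}
\newcommand\cP{\mathscr P}\newcommand\cU{\mathscr U}
\newcommand\fo{\mathfrak o}\newcommand\fp{\mathfrak p}
\DeclareMathOperator{\pic}{Pic}\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\pp}{pp}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\spec}{Spec}

\begin{document}
\title[Integral Picard groups and Noether--Lefschetz divisors]{Integral Picard groups of moduli\\ of lattice polarized K3 surfaces}
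\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every even lattice of signature $(2,n)$, $n\ge3$, with two hyperbolic planes, we show that twelve times any line bundle on the period stack is an integral combination of Heegner divisors, up to a class proportional to the Hodge bundle. The constant $12$ is optimal, already for lattice polarized K3 surfaces, so the integral form of the Noether--Lefschetz conjecture fails for them. For polarized K3 surfaces no factor is needed, and we give a finite presentation of the integral Picard group in every degree.
\end{abstract}
\maketitle

\section*{Introduction}
For moduli of curves, the Picard group is known by generators and relations over $\ZZ$ \cite{Mum,AC}. For moduli of K3 surfaces, the natural candidates for generators are the Hodge class $\lambda$ and the Noether--Lefschetz divisors. Maulik and Pandharipande conjectured that these span the rational Picard group \cite{MP}. Bergeron, Li, Millson and Moeglin proved this, together with its analogue for other orthogonal modular varieties \cite{BLMM}. The rational relations come from Borcherds products \cite{Bor98,Bru}, and a finite set of rational generators is given in \cite{BHK}.

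Let $\cM_d$ be the stack of primitively polarized K3 surfaces of degree $d$ with at most rational double points. Di Lorenzo, Fringuelli and Vistoli proved that $\pic(\cM_d)$ is free abelian of finite rank \cite{DFV}, and torsion-freeness was extended to other modular varieties in \cite{HLMY}. These results do not say how far the Noether--Lefschetz divisors are from generating. Integral generators were found for $d=4,6,8$ in \cite{DL}, and \cite{DFV} leaves the general case open.

We treat this problem for lattice polarizations as well. Let $L$ be an even lattice of signature $(2,n)$, and let $\cP_L$ be the quotient stack of its period domain by the stable orthogonal group. Let $\NL(L)\subset\pic(\cP_L)$ be the subgroup generated by the Heegner divisors and by the classes whose image in $\pic(\cP_L)\otimes\QQ$ lies in $\QQ\lambda$.

\begin{maintheorem}[Theorem \ref{thm:twelve}, Proposition \ref{prop:K3}]
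If $n\ge3$ and $L$ contains two orthogonal hyperbolic planes, then
\[12\cdot\pic(\cP_L)\subset\NL(L).\]
This applies to K3 surfaces polarized by any lattice of rank at most $8$. In that case $\NL(L)$ is generated by $\lambda$ and the Noether--Lefschetz divisors.
\end{maintheorem}

The factor cannot be removed, or replaced by a smaller one.

\begin{maintheorem}[Theorem \ref{thm:sharp}]
The group $\pic(\cP_L)/\NL(L)$ has an element of order $3$ for quartic K3 surfaces containing a line. It has an element of order $4$ for sextic K3 surfaces containing two disjoint lines.
\end{maintheorem}

Integral generation thus fails for a polarization of rank two. In rank one it holds, and we can determine all the relations. Let $N_{n,r}\subset\cM_d$ be the prime divisor whose very general member has, after resolution, the Picard lattice $\left(\begin{smallmatrix}d&r\\ r&2n\end{smallmatrix}\right)$, the first basis vector being the polarization. Put
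\[\Sigma_d=\{(n,r)\in\ZZ^2\mid 0<r\le d/2,\ \ 0\le 2dn<r^2\}.\]
Set $\varepsilon_{n,r}=2$ if $r=d/2=4n+1$, and $\varepsilon_{n,r}=1$ otherwise.

\begin{maintheorem}[Theorem \ref{thm:Md}]
The group $\pic(\cM_d)$ is generated by $\lambda$ and the $N_{n,r}$ with $(n,r)\in\Sigma_d$. The relations are exactly
\begin{equation}\tag{$*$}\label{eq:rel}
\sum_{(n,r)\in\Sigma_d}\frac1{\varepsilon_{n,r}}\Big(\sum_{j\ge1}f(j^2n,jr)\Big)N_{n,r}=\frac{f(0,0)}2\,\lambda,
\end{equation}
where $\sum f(n,r)q^n\zeta^r$ ranges over the weak Jacobi forms of weight $-8$ and index $d/2$ with integer coefficients.
\end{maintheorem}

The main step is a converse theorem for Borcherds products modulo $N$. If a Heegner divisor is divisible by $N$ in the Picard group, a logarithmic derivative produces a Jacobi form over $\ZZ/N$ with that principal part. The number $12$ measures the failure of such forms to lift to $\ZZ$.

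Several ingredients have precedents. The converse theorem over $\CC$ is Bruinier's \cite{Bru}, by a different method. The input of a Borcherds product can be read off from its first two Fourier--Jacobi coefficients \cite{GN}. Logarithmic derivatives modulo primes appear, in one variable, in \cite{BO}. Jacobi forms over $\ZZ$ are studied in \cite{Kra,Gri99,GW,BM}. The role of the primes $2$ and $3$ parallels Borcherds' congruence for theta series \cite{Bor95}, as explained by Hopkins \cite{Hop}.

We do not compute $\pic(\cP_L)/\NL(L)$ for each individual $L$, and we do not treat lattices without two hyperbolic planes.

\subsection*{Structure of the paper}
Section \ref{sec:setup} introduces the stacks and the modular forms that we use. In Section \ref{sec:twelve} we prove the converse theorem modulo $N$ (Proposition \ref{prop:converse}) and bound the obstruction to lifting (Lemma \ref{lem:H1}). In Section \ref{sec:Md} we show that the obstruction vanishes for $\cM_d$ and deduce the presentation. Section \ref{sec:lines} contains the two examples.

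\subsection*{Assumptions}
Period stacks and moduli of K3 surfaces are taken over $\CC$. The stack $\cM_{1,1}$ of elliptic curves is taken over $\ZZ$.

\section{Some period stacks and modular forms}\label{sec:setup}
\subsection{}
In this section we fix notation and collect the facts on modular forms that are needed later. Let $L=U^{\oplus2}\oplus M(-1)$, where $M\ne0$ is even and positive definite, with quadratic form $Q(v)=(v,v)/2$. Let $D_L$ be a component of the period domain. Let $\Gamma_L$ be the group of isometries that preserve $D_L$ and act trivially on $L^\vee/L=M^\vee/M$. Then $\cP_L=[\Gamma_L\backslash D_L]$ is a smooth Deligne--Mumford stack. A \emph{modular form} of weight $k$ is a holomorphic section of $\lambda^{\otimes k}$.

\subsection{}
For $x\in L^\vee$ put $\delta(x)=-(x,x)/2$, and let $\mu(x)$ be its class in $L^\vee/L$. A \emph{principal part} is a finitely supported integer valued function $c$ on the pairs $(\delta,\mu)$ with $0<\delta\equiv Q(\mu)\bmod\ZZ$, such that $c(\delta,\mu)=c(\delta,-\mu)$. Writing $c(x)=c(\delta(x),\mu(x))$, we get a divisor
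\[H(c)=\sum_{x\in L^\vee/\pm1,\ \delta(x)>0}c(x)\,x^\perp\]
on $\cP_L$. By Eichler's criterion \cite[Proposition 3.3]{GHS}, the primitive vectors of $L^\vee$ with given $(\delta,\mu)$ form one orbit, and so define a prime divisor. By M\"obius inversion, $c\mapsto H(c)$ identifies the group $\Pi$ of principal parts with the free abelian group on these prime divisors. Its elements are the \emph{Heegner divisors}.

\subsection{}\label{ss:rational}
We use two results with rational coefficients, from \cite{BLMM,BZ,Bor99,Bru}; see \cite[\S2]{BBFW} for this formulation. First, Heegner divisors span $\pic(\cP_L)\otimes\QQ$. Second, let $g$ be a cusp form of weight $\frac12\rk L$ for the dual Weil representation of $L$, with rational coefficients $g(\delta,\mu)$. Then there is a homomorphism $\varphi_g\colon\pic(\cP_L)\to\QQ$ with
\[\varphi_g(\lambda)=0,\qquad \varphi_g(H(c))=\tfrac12\sum_{\delta,\mu}c(\delta,\mu)g(\delta,\mu).\]

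\subsection{}
Let $E\to\cM_{1,1}$ be the universal curve and $\omega$ its Hodge bundle. The line bundle $\cN=\cO_E(0)\otimes\omega$ is symmetric and is trivialized along the zero section. Let $B$ be a positive definite integral lattice, even or odd. Write its bilinear form as $\sum m_v\,v\otimes v$, with $v\in B^\vee$ and $m_v\in\ZZ$. Each $v$ is a homomorphism $E\otimes B\to E$, and we set $\cL_B=\bigotimes v^*\cN^{\otimes m_v}$. By the theorem of the cube, $\cL_B$ does not depend on the chosen expression. It is therefore compatible with sublattices and orthogonal sums, and $\cL_{B(m)}=\cL_B^{\otimes m}$. It is relatively ample, so its direct image $\cE_B$ on $\cM_{1,1}$ is a vector bundle that commutes with base change. For a ring $R$ put
\[J_{k,B}(R)=H^0(\cM_{1,1}\otimes R,\ \cE_B\otimes\omega^{k}).\]

Suppose that $B$ is even. The canonical section of $\cN$ is $\vartheta/\eta^3$, and $J_{k,B}(\CC)$ is the usual space of weakly holomorphic Jacobi forms. On the Tate curve $\cE_B$ is free on the theta series. Hence $f\in J_{k,B}(R)$ has an expansion $\sum f(n,v)q^n\zeta^v$, with $n\in\ZZ$ and $v\in B^\vee$. The coefficient $f(n,v)$ depends only on $\delta=Q(v)-n$ and $v\bmod B$, and vanishes for large $\delta$. For even $k$, the coefficients with $\delta>0$ form a principal part $\pp(f)$ with values in $R$. Since $\cM_{1,1}$ is smooth over $\ZZ$ with integral fibres, the $q$-expansion principle holds: a complex form with coefficients in a subring $R$ lies in $J_{k,B}(R)$.

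\subsection{}\label{ss:tube}
An isotropic basis vector $e_0$ of the first copy of $U$ realizes $D_L$ as a tube domain. Fourier expansions are series in the monomials
\[T^x=q^n\zeta^v\xi^m,\qquad x=(n,v,m)\in\ZZ\oplus M^\vee\oplus\ZZ\subset L^\vee,\]
where $\delta(x)=Q(v)-nm$. A modular form of weight $k$ involves only $x$ with $n,m\ge0$ and $\delta(x)\le0$. Its coefficient of $\xi^m$ is a section of $\cL_M^{\otimes m}\otimes\omega^k$. If $\delta(x)>0$, the divisor of $1-T^x$ is the sum of the hyperplanes $(x+ie_0)^\perp$, $i\in\ZZ$.

For $f\in J_{0,M}(\ZZ)$ write $f(x)=f(nm,v)$. The Borcherds product $\Psi_f$ is a meromorphic modular form of weight $f(0,0)/2$, with a multiplier of finite order and with divisor $H(\pp f)$; see \cite[Theorem 13.3]{Bor98}, \cite{Bor99} and \cite{Gri18}. Up to a monomial it equals
\begin{equation}\label{eq:product}
\prod_{x>0}(1-T^x)^{f(x)},
\end{equation}
where vectors are ordered lexicographically by $m$, $n$, $v$. The partial product over $m>0$ has the form $1+\sum_{m>0} u_m\xi^m$, with $u_m\in J_{0,M(m)}(\ZZ)$.

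The next lemma uses theta series as in the quasi-pullbacks of \cite{BKPS}.

\begin{lemma}\label{lem:Psi}
Given finitely many pairs $(\delta,\mu)$, there is $f\in J_{0,M}(\ZZ)$ with nonnegative coefficients, positive on these pairs, such that $\Psi_f$ is a modular form of positive weight vanishing on the Baily--Borel boundary.
\end{lemma}
\begin{proof}
For each of the finitely many orbits of primitive isotropic sublattices $I\subset L$, add to our pairs the invariants of some $x\in I^\perp$ with $\delta(x)>0$. The closure of $x^\perp$ contains the boundary component of $I$.

Embed $M$ primitively in a positive definite even unimodular lattice; this lattice projects onto $M^\vee$. Add copies of $E_8$ to reach rank $24j$, restrict the theta function to $M\otimes\CC$, and divide by $\Delta^j$. The coefficient of $q^n$ in $\Delta^{-j}$ is positive for all $n\ge-j$. So for large $j$ the result is positive on our pairs and has positive constant term. A multiple of it has integral weight and trivial multiplier.
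\end{proof}

\begin{lemma}\label{lem:bounded}
The Fourier coefficients of a modular form $F$ lie in a finitely generated field $K\subset\CC$, and are bounded for every discrete valuation of $K$.
\end{lemma}
\begin{proof}
We reduce to the Siegel case, where the coefficients of a modular form of any level generate a finitely generated subgroup of $\CC$ \cite{Shi}, \cite[V.1]{FC}.

The Kuga--Satake construction embeds $D_L$ equivariantly in the Siegel space of the Clifford algebra $C$ of $L\otimes\QQ$. The Hodge bundle pulls back to $\lambda^{\otimes w}$ for some $w>0$. Use the Lagrangians $e_0C$ and $e_0'C$, where $e_0,e_0'$ is the isotropic basis of $U$. Then the embedding is $\QQ$-linear in tube coordinates. Thus each coefficient of the restriction of a Siegel form is a finite sum of coefficients of that form.

By \cite[Proposition 1.15]{Del71}, some finite cover of $\Gamma_L\backslash D_L$ embeds in a Siegel modular variety. The embedding extends to the Baily--Borel compactifications \cite{Pink}, and the extension is finite because $\lambda$ is ample. So if $w$ divides the weight of $F$, then $F$ is integral over the ring of restricted Siegel forms, and is a quotient of two of them.

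If $F\ne0$ has arbitrary weight $k$, then it is still integral, since $F^w$ is. Also $J_{-k,M}(\ZZ)\neq0$: for odd $k$ we have $-1\notin\Gamma_L$, so odd theta functions exist. Multiply a nonzero element by a high power of $\Delta^w$ and take its additive lift \cite{Gri95}, \cite[Theorem 14.3]{Bor98}. This gives a modular form $F'\ne0$ with integer coefficients such that $w$ divides the weight of $FF'$.

Let $K$ be generated by the coefficients of the finitely many Siegel forms just used, and let $\fo$ be a discrete valuation ring of $K$. For a suitable $e$, the series $F$ is integral over
\[K\otimes_\fo\fo[\tfrac1eM^\vee][[q^{1/e},\xi^{1/e}]]\]
and lies in its fraction field. This ring is regular, hence normal, so it contains $F$.
\end{proof}

\section{Computation of the Picard group of $\cP_L$ up to a factor $12$}\label{sec:twelve}
\subsection{}
The goal of this section is the following statement.

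\begin{theorem}\label{thm:twelve}
Any integer that kills $H^1(\cM_{1,1},\cE_M)$ also kills $\pic(\cP_L)/\NL(L)$. In particular, $12\cdot\pic(\cP_L)\subset\NL(L)$.
\end{theorem}

\begin{lemma}\label{lem:dlog}
Let $\fo$ be a discrete valuation ring of mixed characteristic $(0,p)$ with uniformizer $\pi$, and let $N$ be a power of $p$. Let $R\supset\fo$ be a regular domain in which $\pi$ is prime, and $\partial$ an $\fo$-linear derivation of $R$. Let $G\ne0$ be in the fraction field of $R$. Suppose that every height one prime $\fp$ satisfies $\partial\fp\subset\fp$ or $N\mid\ord_\fp G$. Then $\partial G/G\in R+NR_{(\pi)}$.
\end{lemma}
\begin{proof}
Since $\partial\pi=0$, we have $\partial G/G\in R_{(\pi)}$. The $R$-module $R_{(\pi)}/(R+NR_{(\pi)})$ is killed by $N$, so we may localize at a maximal ideal containing $\pi$. Then $R$ is factorial. Write $G=u\prod g_i^{k_i}$, with $u$ a unit and the $g_i$ distinct primes, so that $\partial G/G=\partial u/u+\sum k_i\,\partial g_i/g_i$. The terms with $(g_i)$ stable under $\partial$ lie in $R$, and the others lie in $NR_{(\pi)}$.
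\end{proof}

\begin{proposition}\label{prop:converse}
Let $c\in\Pi$ and $N\ge1$. If the class of $H(c)$ lies in $N\pic(\cP_L)+\ZZ\lambda$, then $c\bmod N$ is the principal part of an element of $J_{0,M}(\ZZ/N)$.
\end{proposition}
\begin{proof}
We may assume that $N$ is a power of a prime $p$, and that $c\ge0$.

\emph{Step 1: we may assume that $\Gamma_L$ acts freely outside a Heegner divisor.}
Choose a prime $\ell\ge7$ different from $p$. Let $M'=\ell M\subset M$ and $L'=U^{\oplus2}\oplus M'(-1)$. Then $\Gamma_{L'}\subset\Gamma_L$, and $H(c)$ pulls back to $H(c')$, where $c'$ is the extension of $c$ by zero from $L^\vee$ to $L'^\vee$. Suppose that a form of index $M'$ has principal part $c'$. Take its trace along the \'etale isogeny $E\otimes M'\to E\otimes M$ and divide by the degree, which is prime to $p$. This discards the exponents outside $M^\vee$ and averages the remaining coefficients over $M/M'$. The result has principal part $c$, so it is enough to treat $L'$.

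Let $\gamma\ne1$ be an element of finite order in $\Gamma_{L'}$. Since $(\gamma-1)L'^\vee\subset L'$, the index $[L'^\vee:L']\ge49^{\rk M}$ divides $\det(\gamma-1)$. But $|\det(\gamma-1)|\le2^{\rk M+4}$, so the determinant is zero. Thus the invariant sublattice of $\gamma$ and its orthogonal complement are both nonzero. Every fixed point of $\gamma$ is orthogonal to one of them. There are finitely many conjugacy classes of such $\gamma$, which proves the claim.

\emph{Step 2: a modular form that is locally an $N$-th power.}
By Lemma \ref{lem:Psi}, choose $\Psi=\Psi_f$ vanishing on the boundary and on the non-free locus, with $f$ positive on the support of $c$. Then $Y=\{\Psi\ne0\}\subset\cP_L$ is a smooth affine variety.

By hypothesis there is a meromorphic modular form $F$ with divisor $H(c)+NZ$, for some divisor $Z$. After multiplying by an $N$-th power, we may assume that $F$ is holomorphic. Choose rational functions $h_i$ that generate $\cO(Z)$ on $Y$, and write each as a quotient of modular forms. The sections $Fh_i^N$ are regular on $Y$ and have no common zero there. As $Y$ is affine, there are modular forms $A_i,P_i$ and integers $j,j'$ with
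\[P_i=Fh_i^N\Psi^j,\qquad \sum_iA_iP_i=\Psi^{j'}.\]

By Lemma \ref{lem:bounded}, these finitely many forms have bounded coefficients in a finitely generated field $K$. Choose a discrete valuation ring $\fo$ of $K$ with residue characteristic $p$ and uniformizer $\pi$. Scale $F$ so that it has coefficients in $\fo$ and is nonzero modulo $\pi$. We will expand all these forms in $R[1/\pi]$, for two kinds of regular rings $R$. A height one prime $\fp$ of $R$ not containing $\pi\Psi$ has $\ord_\fp P_i=0$ for some $i$. Therefore
\begin{equation}\label{eq:div}
N\mid\ord_\fp F\qquad\text{whenever }\pi\Psi\notin\fp R_\fp.
\end{equation}
The derivation will always be $\partial=\xi\,\partial/\partial\xi$.

\emph{Step 3: construction of the Jacobi form.}
Let $\spec R_0$ be a connected \'etale chart of $E\otimes M$ over $\fo$, with integral special fibre, on which $\cL_M$ and $\omega$ are trivial. Put $R=R_0[[\xi]]$. By the $q$-expansion principle, the Fourier--Jacobi expansions of our forms lie in $R[1/\pi]$, and $F\in R\smallsetminus\pi R$.

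By \ref{ss:tube}, $\Psi$ is the product of a power of $\xi$, an element of $R_0$ and a unit. So a height one prime containing $\pi\Psi$ is either $(\xi)$ or extended from $R_0$, and in both cases it is stable under $\partial$. By \eqref{eq:div} and Lemma \ref{lem:dlog}, there is $\Omega\in R/N$ with
\begin{equation}\label{eq:Omega}
\partial F=\Omega F\pmod N.
\end{equation}
It is unique, because $F$ is not a zero divisor in $R/N$. Changing the trivializations multiplies $\xi$ and $F$ by units of $R_0$, which affects neither $\partial$ nor $\partial F/F$. The local solutions therefore glue to a series $\Omega=\sum_{m\ge0}\Omega_m\xi^m$, where $\Omega_m$ is a section of $\cL_M^{\otimes m}$ over $\fo/N$. In particular $\Omega_1\in J_{0,M}(\fo/N)$.

\emph{Step 4: the principal part of $\Omega_1$ is $-c$.}
Fix $a\in M^\vee$. For $x=(n,v,m)$ put
\[n'=n-(a,v)+mQ(a),\qquad v'=v-ma,\]
so that $\delta(x)=Q(v')-n'm$. Choose $e$ such that $n'$ always lies in $\frac1e\ZZ$. We change coordinates so that $T^x=q^{n'}\zeta^{v'}\xi^m$, and put
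\[R=\fo[M^\vee][[q^{1/e},\xi]]\ \subset\ R'=\fo[M^\vee]((q^{1/e}))[[\xi]].\]
In a modular form only $n',m\ge0$ occur, each pair with finitely many $v'$. So our forms lie in $R[1/\pi]$. Since $\delta$ is bounded above on the support of each $\Omega_m$, the series $\Omega$ lies in $R'/N$, and \eqref{eq:Omega} holds there.

Let $X$ be the set of $x>0$ such that $f(x)\ne0$ and either $m>0>n'$ or $m=n'=0$. On $X$ the function $\delta(x)=Q(v')+|n'|m$ is positive and bounded, so $X$ is finite. The factors of \eqref{eq:product} with $x\notin X$ are units of $R$, except for finitely many with $m=0>n'$, which are monomials times units. Hence $\Psi$ is a monomial times a unit of $R$ times $\prod_{x\in X}(1-T^x)^{f(x)}$. Put
\[W=\prod_{x\in X}(1-T^x)^{c(x)}.\]

We claim that Lemma \ref{lem:dlog} applies to $F/W$. We may adjoin finitely many roots of unity to $K$, since this does not affect the congruence to be proved. The primes $(\pi)$, $(q^{1/e})$ and $(\xi)$ are stable under $\partial$. By \eqref{eq:div}, it remains to consider the prime factors of $1-T^x$ for $x\in X$.

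Let $y$ be the primitive vector of $\frac1e\ZZ\oplus M^\vee\oplus\ZZ$ on the ray of $x$, in the new coordinates. Up to a monomial and a sign, $1-T^x$ is a product of elements $b$, each obtained from some $T^y-\epsilon$ by clearing the power of $q$ in the denominator. Here $\epsilon$ is a root of unity. Such a $b$ is prime in $\fo[M^\vee][q^{1/e},\xi]$. It is homogeneous for suitable positive weights of $q$ and $\xi$, so it stays prime in the completion $R$.

Group the terms of $F$ by cosets of $\ZZ y$. Since $\delta(y)>0$, each group is a monomial times a polynomial in $T^y$. Now $b^i$ divides $F$ in $R$ if and only if all these polynomials are divisible by $(T^y-\epsilon)^i$. By uniqueness of Fourier expansions, this holds if and only if the holomorphic function $F$ vanishes to order at least $i$ along $\{T^y=\epsilon\}$. Thus $\ord_bF$ is congruent modulo $N$ to the multiplicity of $H(c)$ along this locus. By \ref{ss:tube}, that multiplicity is $\ord_bW$. This proves the claim.

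We obtain $h\in R$ with $W\partial F-F\partial W=hFW$ in $R'/N$. Neither $F$ nor $W$ is a zero divisor in this ring. Comparing with \eqref{eq:Omega} gives
\[\Omega=h-\sum_{x\in X,\ m>0}c(x)\,\frac{m\,T^x}{1-T^x}.\]
Take $x=(n,a,1)$ with $\delta(x)>0$. Then $n'=-\delta(x)<0$, so $T^x$ does not occur in $h$. Its coefficient in $\Omega$ is therefore $-c(x)$. As $a$ was arbitrary, $\pp(\Omega_1)=-c$.

Finally, $\fo/N$ is a free $\ZZ/N$-module with a basis containing $1$. Applying a linear retraction $\fo/N\to\ZZ/N$ to $-\Omega_1$ gives the required form.
\end{proof}

\begin{lemma}\label{lem:H1}
The group $H^1(\cM_{1,1},\cE_M)$ is killed by $12$.
\end{lemma}
\begin{proof}
We localize at a prime $p$. The stacks $\cM_1(2)$ over $\ZZ[\frac12]$ and $\cM_1(3)$ over $\ZZ[\frac13]$ are quotients of affine schemes by $\mathbb G_m$, so they have no higher coherent cohomology. For odd $p$, the trace from $\cM_1(2)$ shows that $3$ kills our group.

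Let $p=2$, and let $\sigma$ be the action of the automorphism $-1$ of $E$. The cover $\cM_0(3)\simeq\cM_1(3)\times B\langle\sigma\rangle$ of $\cM_{1,1}$ has degree $4$. So it is enough to show that the sheaf $\ker(1+\sigma)/(1-\sigma)\cE_M$ vanishes near the points of characteristic $2$.

For a positive definite integral lattice $B$, let $r_B$ be the rank of its bilinear form modulo $2$. Call $B$ \emph{good} if, locally near these points, $\cE_B$ with the involution $(-1)^{r_B}\sigma$ is a direct summand of a permutation module. Since $M$ is even, so is $r_M$. Hence it suffices to prove that $M$ is good.

For $B=\langle k\rangle$ the involution is pullback by $-1$ on the functions with a pole of order at most $k$ at the origin. In Weierstrass coordinates these have the basis $x^i$ (for $2i\le k$) and $yx^i$ (for $2i+3\le k$), and $y\mapsto-y-a_1x-a_3$. In characteristic $2$ one of $a_1,a_3$ is a unit. So the $yx^i$ and their images can be completed to a basis by polynomials in $x$, and at least one polynomial is needed. Thus $\langle k\rangle$ is good, and has a trivial summand.

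It follows that orthogonal sums of lattices of rank one are good, and that $B$ is good whenever $B\oplus\langle k\rangle$ is. If $B'\subset B$ has odd index, the trace makes $\cE_B$ a summand of $\cE_{B'}$, so $B$ is good whenever $B'$ is. For large $j$, all $2$-adic Jordan components of $M\oplus\langle1\rangle\oplus\langle2\rangle\oplus\langle4\rangle\oplus\dots\oplus\langle2^j\rangle$ are of odd type. This lattice therefore has an orthogonal basis over $\ZZ_{(2)}$, hence a diagonal sublattice of odd index. So $M$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twelve}]
Let $\alpha\in\pic(\cP_L)$. By \ref{ss:rational}, $N\alpha=H(c)$ for some $N\ge1$ and $c\in\Pi$. By Proposition \ref{prop:converse}, $c\equiv\pp(\psi)$ for some $\psi\in J_{0,M}(\ZZ/N)$. Suppose that $k$ kills $H^1(\cM_{1,1},\cE_M)$. The exact sequence
\[J_{0,M}(\ZZ)\longrightarrow J_{0,M}(\ZZ/N)\longrightarrow H^1(\cM_{1,1},\cE_M)\]
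shows that $k\psi$ lifts to some $f\in J_{0,M}(\ZZ)$. So $kc=\pp(f)+Nc'$ with $c'\in\Pi$. Then $N(k\alpha-H(c'))$ is the divisor class of $\Psi_f$, which is rationally a multiple of $\lambda$. Hence $k\alpha\in\NL(L)$. By Lemma \ref{lem:H1} we can take $k=12$.
\end{proof}

For K3 surfaces, the Heegner divisors are the Noether--Lefschetz divisors, and $\NL(L)$ has a simpler description.

\begin{proposition}\label{prop:K3}
Let $S$ be a primitive sublattice of the K3 lattice, of signature $(1,\rho-1)$ with $\rho\le8$. Then $L=S^\perp$ contains $U^{\oplus2}$. The torsion of $\pic(\cP_L)$ is generated by the line bundle $\det$ attached to the determinant character, and $\lambda$ is primitive modulo torsion. The group $\NL(L)$ is generated by $\lambda$ and the Heegner divisors.
\end{proposition}
\begin{proof}
By \cite[Theorems 1.12.4 and 1.14.4]{Nik}, $S\oplus\langle-2\rangle$ embeds primitively in $U\oplus E_8(-1)^{\oplus2}$, and the primitive embedding of $S$ in the K3 lattice is unique up to isometry. So $L=U^{\oplus2}\oplus M(-1)$, and $M$ contains a root. The form on $L$ has rank at least $22-2\rho\ge6$ modulo every prime. By \cite[Theorem 1.7]{GHS}, the determinant is then the only nontrivial character of $\Gamma_L$. This gives the torsion, as in \cite[\S2]{DFV}.

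The sublattice $U^{\oplus2}\oplus\langle-2\rangle$ gives a morphism from the stack $\cA_2$ of principally polarized abelian surfaces to $\cP_L$, compatible with the Hodge classes. The Picard group of the open substack of Jacobians is generated by $\lambda$ \cite{Vis}. Its complement is irreducible, and twice this complement is the divisor of Igusa's form of weight $10$. So $\lambda$ generates $\pic(\cA_2)$ modulo torsion, and it is primitive modulo torsion on $\cP_L$ too.

It remains to express $\det$ in terms of $\lambda$ and Heegner divisors. By \cite[Corollary 1.12.3]{Nik}, $M$ embeds primitively in a positive definite even unimodular lattice of rank $24$. Let $f$ be the restriction of its theta function, divided by $\Delta$. Then $\Psi_f$ has integral weight and vanishes to order one on the mirror of a root of $U$. Its character is therefore the determinant, which gives the required relation.
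\end{proof}

\section{The Picard group of $\cM_d$}\label{sec:Md}
\subsection{}
We now take $M=E_8^{\oplus2}\oplus\langle d\rangle$, and write $\cP_d=\cP_L$ and $t=d/2$.

\begin{theorem}\label{thm:Md}
The group $\pic(\cM_d)$ is generated by $\lambda$ and the $N_{n,r}$ with $(n,r)\in\Sigma_d$. The relations \eqref{eq:rel} have integer coefficients, they hold in $\pic(\cM_d)$, and every relation among these generators is one of them.
\end{theorem}

\subsection{}
The theta function of $E_8$ is a section of the line bundle $\cE_{E_8}\otimes\omega^4$. It has no zero in characteristic zero and does not vanish identically modulo any prime, so it has no zero at all. Hence $\cE_M\simeq\cE_{\langle d\rangle}\otimes\omega^{-8}$. This identifies $J_{0,M}$ with the weakly holomorphic Jacobi forms $\sum f(n,r)q^n\zeta^r$ of weight $-8$ and index $t$ in the sense of \cite{EZ}. Principal parts correspond, with $\delta=r^2/4t-n$ and $\mu=r\bmod 2t$.

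We index principal parts, and the prime Heegner divisors $P_{n,r}\subset\cP_d$, by the pairs $(n,r)$ with $0\le r\le t$ and $4tn<r^2$. The set $\Sigma_d$ consists of the pairs with $n\ge0$. A form is weak, meaning that it involves no negative power of $q$, exactly when its principal part is supported on $\Sigma_d$.

\begin{lemma}\label{lem:vanish}
We have $H^1(\cM_{1,1},\cE_{\langle 2t\rangle}\otimes\omega^{-8})=0$ for all $t\ge1$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:H1} we may work over $\ZZ_{(p)}$ with $p=2$ or $3$. The rings of weakly holomorphic modular forms modulo $2$ and $3$ are $\mathbb F_2[a_1,\Delta^{\pm1}]$ and $\mathbb F_3[b_2,\Delta^{\pm1}]$ \cite{Del75}. In both cases the even weight part is generated by $b_2$ and $\Delta^{\pm1}$, and $b_2^2$, $b_2^3$ lift to $c_4$, $-c_6$. So all forms of even weight $k\not\equiv2\pmod{12}$ lift, and the torsion group $H^1(\cM_{1,1},\omega^k)$ vanishes for such $k$.

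Suppose that $t\le4$. The polynomials in the Weierstrass coordinate $x$ form a subbundle of $\cE_{\langle2t\rangle}\otimes\omega^{-8}$. It is filtered by $\omega^{-8},\omega^{-6},\dots,\omega^{2t-8}$, so it has no $H^1$. A section of $\cE_{\langle2t\rangle}\otimes\omega^{-8}$ modulo $p$ is invariant under $-1$, so it lies in this subbundle, and therefore it lifts. This proves the lemma for $t\le4$.

For $t\ge5$ we use induction. If $p=2$, multiplication by the third division polynomial embeds $\cN^{\otimes2(t-4)}$ in $\cN^{\otimes2t}$. The cokernel is a line bundle on $\cM_1(3)\subset E$. If $p=3$, the square of the second division polynomial embeds $\cN^{\otimes2(t-3)}$ in $\cN^{\otimes2t}$. The cokernel is an extension of two line bundles on $\cM_1(2)\subset E$. These cokernels have no higher cohomology after twisting by $\omega^{-8}$. So the group for $t$ is a quotient of the group for $t-4$ or $t-3$.
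\end{proof}

\begin{lemma}\label{lem:reduce}
Every principal part is congruent modulo $\pp(J_{0,M}(\ZZ))$ to one supported on $\Sigma_d$. A principal part $c$ is supported on $\Sigma_d$ if and only if $H(c)$ is a combination of the $P_{n,r}$ with $(n,r)\in\Sigma_d$.
\end{lemma}
\begin{proof}
In every even weight $k\ge4$ and every index there is an integral weak Jacobi form $1+O(q)$ \cite[Corollary 3.3]{GW}. Multiply such forms by powers of $\phi_{-2,1}=\zeta-2+\zeta^{-1}+O(q)$. We see that in even weight $k\ge4$ and index $t$, every symmetric integral Laurent polynomial of degree at most $t$ is the $q^0$-term of an integral weak form. Take $k=12j-8$ and divide by $\Delta^j$. The resulting forms let us remove the terms with $n=-j$ from a principal part, for decreasing $j\ge1$.

Let $|\mu|$ be the least absolute value of a representative of $\mu\in\ZZ/2t$. Then $\Sigma_d$ is defined by $\delta\le|\mu|^2/4t$. Since $|j\mu|\le j|\mu|$, if the invariants of $jx$ lie in $\Sigma_d$, so do those of $x$. For primitive $x$, the multiplicity of $x^\perp$ in $H(c)$ is $\sum_{j\ge1}c(jx)$. The second assertion follows by descending induction on $\delta$.
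\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Md}]
By Theorem \ref{thm:twelve}, Lemma \ref{lem:vanish} and Proposition \ref{prop:K3}, the group $\pic(\cP_d)$ is generated by $\lambda$ and the Heegner divisors. By Proposition \ref{prop:K3}, every Borcherds product has integral weight, and its divisor class lies in $\ZZ\lambda+\ZZ\det$. So by Lemma \ref{lem:reduce}, $\pic(\cP_d)$ is generated by $\lambda$, $\det$ and the $P_{n,r}$ with $(n,r)\in\Sigma_d$.

We use the morphism $\cP_d\to\cM_d$ of \cite{DFV}. It is shown there to be injective on Picard groups, to be an isomorphism away from the mirrors of the $(-2)$-vectors, and to ramify to order two along them. The mirrors form the divisor $P_{-1,0}$ and, if $t\equiv1\pmod4$, the divisor $P_{(t-1)/4,t}$. So for $(n,r)\in\Sigma_d$ the pullback of $N_{n,r}$ is $\varepsilon_{n,r}P_{n,r}$.

For a mirror $P$, let $\chi_P\colon\pic(\cP_d)\to\ZZ/2$ record how the reflection acts on the fibre at a general point of $P$. It is nonzero on $P$ and on $\det$. It is zero on $\lambda$, on all other prime divisors, and on $\pic(\cM_d)$. Write a class from $\cM_d$ in our generators. The first mirror shows that $\det$ does not occur. The second, when it exists, shows that the coefficient of $P_{(t-1)/4,t}$ is even. This proves generation.

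Let $f$ be an integral weak form. By Lemma \ref{lem:reduce}, the divisor of $\Psi_f$ gives \eqref{eq:rel} in $\pic(\cP_d)$, up to a multiple of $\det$. The same two characters show that $\det$ does not occur and that the coefficients of \eqref{eq:rel} are integers.

Conversely, a relation among the generators pulls back to $H(c)=k\lambda$, with $c$ supported on $\Sigma_d$. By Proposition \ref{prop:converse} and Lemma \ref{lem:vanish}, the class of $c$ in $\Pi/\pp(J_{0,M}(\ZZ))$ is divisible by every integer. This group is finitely generated by Lemma \ref{lem:reduce}, so $c=\pp(f)$ for an integral form $f$, which is weak. Since $\lambda$ has infinite order, $k=f(0,0)/2$.
\end{proof}

\begin{remark}
By \cite[Theorem 9.3]{EZ} and \cite[Theorem 1.9]{Gri99}, it is enough to take for $f$ the products of $\phi_{-2,1}^4$ with the monomials of index $t-4$ in the standard forms $\phi_{0,1},\dots,\phi_{0,4}$. For $d\le6$ there is no relation. For $d=8$ the relations are generated by
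\[N_{0,4}-8N_{0,3}+29N_{0,2}-35N_{0,1}=35\lambda.\]
In these degrees we get a basis made of $\lambda$ and elliptic Noether--Lefschetz divisors, in agreement with \cite{DL}.
\end{remark}

\section{The Picard groups of moduli of K3 surfaces containing lines}\label{sec:lines}
\subsection{}
We finally show that the constant $12$ is optimal. Let $s\in\{1,2\}$ and $d=2s+2$. Let $S$ be the lattice with basis $h,\ell_1,\dots,\ell_s$, where $h^2=d$, $h\cdot\ell_i=1$, $\ell_i^2=-2$, and $\ell_1\cdot\ell_2=0$ if $s=2$. Embed it primitively in the K3 lattice $\Lambda$, and let $L=S^\perp$.

\begin{theorem}\label{thm:sharp}
The group $\pic(\cP_L)/\NL(L)$ has an element of order $3$ if $s=1$, and an element of order $4$ if $s=2$.
\end{theorem}

\subsection{}
The vector $u=2h+\sum\ell_i$ is orthogonal to the $\ell_i$. Its square is $2w$, where $w=9$ for $s=1$ and $w=14$ for $s=2$. For $\beta\in\Lambda$ put $b_i=\beta\cdot\ell_i$ and $\kappa=\beta\cdot u$. The projection $x\in L^\vee$ of $\beta$ satisfies
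\begin{equation}\label{eq:delta}
\delta(x)=\frac{\kappa^2}{4w}-\frac14\sum_ib_i^2-\frac{\beta^2}2,
\end{equation}
and $\mu(x)$ corresponds to the class of $(\kappa,b)$ in $S^\vee/S\simeq L^\vee/L$.

Consider the roots orthogonal to $h$ for which $b$ is the $i$-th unit vector. Their projections are exactly the vectors of $L^\vee$ with $\delta=\delta_0:=\frac34+\frac1{4w}$ in a certain class $\mu_i\neq-\mu_i$. Let $Z_i$ be the sum of the corresponding hyperplanes.

If $s=2$, the exchange of $\ell_1$ and $\ell_2$ extends to an isometry of $\Lambda$ \cite[Theorem 1.14.4]{Nik}. After composing, if necessary, with the reflection in a vector of square $2$ in $L$, it preserves $D_L$. We get an automorphism $\iota$ of $\cP_L$ over $\cP_d$, which exchanges $Z_1$ and $Z_2$.

\begin{lemma}\label{lem:phi}
There is a homomorphism $\varphi\colon\pic(\cP_L)\to\QQ$ with $\varphi(Z_1)=1$ that vanishes on all prime Heegner divisors with $\delta<\frac34$. If $s=1$, then $\varphi(\NL(L))\subset\frac12\ZZ$. If $s=2$, then $\varphi(\NL(L))\subset\ZZ$ and $\varphi\circ\iota^*=-\varphi$.
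\end{lemma}
\begin{proof}
We first define a cusp form $(g^\circ_b)_{b\in(\ZZ/2)^s}$ for the Weil representation of $\langle-2\rangle^{\oplus s}$. For $s=1$, take the theta components $g^\circ_0=-2q+\cdots$ and $g_1^\circ=q^{3/4}+\cdots$ of $\Delta\phi_{-2,1}$, which have weight $\frac{19}2$. For $s=2$, take $g^\circ_{10}=-g^\circ_{01}=\eta^{18}$ and $g^\circ_{00}=g^\circ_{11}=0$, of weight $9$. This is modular because the antisymmetric vector spans the determinant of the Weil representation of $\langle-2\rangle$. That character agrees with the character of $\eta^{18}$ on $\tau\mapsto\tau+1$, which generates the abelianization of $\mathrm{Mp}_2(\ZZ)$.

Multiply by the theta series of $\ZZ u$, and pass from $\ZZ u\oplus\bigoplus\ZZ\ell_i$ to its overlattice $S$. This gives a cusp form $g$ of weight $\frac12\rk L$ for the Weil representation of $S$, which is dual to that of $L$. Explicitly,
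\[g_\mu=\sum q^{\kappa^2/4w}g_b^\circ,\]
summed over the $(\kappa,b)\in\ZZ\times(\ZZ/2)^s$ with $\kappa\equiv\sum b_i\pmod 2$ that represent $\mu$. Its coefficients are integers, they vanish for $\delta<\frac34$, and $g(\delta_0,\mu_1)=1$.

Take $\varphi=\varphi_g$ as in \ref{ss:rational}. If $s=2$, then $g$ changes sign under $\iota$. Moreover only odd $\kappa$ contribute, so the exponents of $g$ have denominator divisible by $8$. Hence $g_\mu=0$ whenever $\mu=-\mu$, and $\varphi$ is integral on Heegner divisors.
\end{proof}

\subsection{}
Let $\cU\subset\cP_L$ be the complement of the prime Heegner divisors with $\delta<\frac34$. By excision, $\varphi$ factors through $\pic(\cU)$. We will freely remove closed substacks of codimension at least two from $\cU$, keeping it stable under $\iota$. On $\cU$ the divisors $Z_i$ are reduced and irreducible, since an imprimitive vector with $\delta=\delta_0$ defines a removed hyperplane. They are distinct by Lemma \ref{lem:phi}. The morphism $\cU\to\cP_d\to\cM_d$ gives a family of K3 surfaces with rational double points, polarized by $h$.

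\begin{lemma}\label{lem:lines}
Outside codimension two, this is a family of quartic surfaces if $s=1$, and of complete intersections of type $(2,3)$ if $s=2$. It contains disjoint families of lines $C_1,\dots,C_s$. The subscheme of $C_i$ where the Jacobian matrix of the equations drops rank is finite over $\cU$, and the direct image of its cycle is $Z_i$.
\end{lemma}
\begin{proof}
For $\beta\in\Lambda$ let $\beta'$ be its projection to $h^\perp$. Then $\delta(x)\le-\beta'^2/2$. If $\beta=kh+\sum k_i\ell_i\in S$, then $-\beta'^2/2=\sum k_i^2+(\sum k_i)^2/2d$, which is either zero or greater than $1$. So $S$ contains no root orthogonal to $h$, and no isotropic class of degree $1$ or $2$. An isotropic class of degree $1$ or $2$ outside $S$ has $\delta(x)\le\frac12$, so it is not algebraic at any point of $\cU$. By \cite{SD}, $h$ therefore embeds the surfaces as stated.

By \eqref{eq:delta}, a root orthogonal to $h$ with $\sum b_i^2\ge2$ has $\delta(x)\le\frac47$. So at a point of $\cU$, an algebraic root orthogonal to $h$ with $b_i\ne0$ exists if and only if the point lies on $Z_i$.

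On a smooth fibre $\ell_i$ is the class of a line. By properness of the Grassmannian, these lines extend to a family $C_i$ outside codimension two. On the minimal resolution of any fibre we have $\ell_i=\widetilde C+A$. Here $\widetilde C$ is the strict transform of the line, and $A$ is supported over the singular points on the line. If there are no such points, $\ell_i$ is orthogonal to all exceptional curves. If there are, it is not: otherwise $A\ne0$ and $\widetilde C^2=\ell_i^2+A^2<-2$. Thus the surface is singular somewhere on $C_i$ exactly over $Z_i$. Since the singularities are isolated, the degeneracy scheme is finite over $\cU$. For $s=2$, outside $Z_1\cap Z_2$ one of the lines lies in the smooth locus, so $\ell_1\cdot\ell_2=0$ forces them to be disjoint.

It remains to compute the multiplicity. At a very general point of $Z_i$, the only algebraic roots orthogonal to $h$ are the pair $\pm\beta$ defining the hyperplane. So the surface has a single node. By the Morse lemma with parameters, the family near the node is
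\[z_1z_2=z_3(z_3-\nu),\qquad C_i=\{z_1=z_3=0\},\]
where $\nu$ is a function on an open subset of $D_L$. The degeneracy scheme is $\{z_2=\nu=0\}\subset C_i$, and maps isomorphically onto $\{\nu=0\}$. The holomorphic two-form is a unit times $dz_1\wedge dz_3/z_1$, so its period on the vanishing cycle $\pm\beta$ is a unit times $\nu$. This period is a reduced equation of the hyperplane. Hence the multiplicity is one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Write the ambient projective bundle as the bundle of lines $\mathbb P(V)$, and $C_i=\mathbb P(W_i)$. A priori $V$ is only defined locally, up to tensoring with a line bundle. For $s=2$ we fix it by trivializing $V/(W_1\oplus W_2)$. For $s=1$ we will only use a class that is unchanged by tensoring.

Put $w_i=c_1(W_i^\vee)$ and $H=c_1(\cO(1))$. Under $C_1\to\cU$, the classes $H$ and $H^2$ push forward to $1$ and $w_1$. The normal bundle of the surfaces has Chern roots $jH+\gamma_j$, where $j$ runs over the degrees of the equations and $\gamma_j$ is pulled back from $\cU$. Along $C_1$, the Jacobian matrix is a map from $V/W_1$, of rank $s+1$, to a bundle $G$ of rank $s$ with Chern roots $\alpha_j=(j-1)H+\gamma_j$. By Lemma \ref{lem:lines} and the Porteous formula, $Z_1$ is the direct image of $c_2((V/W_1)^\vee-G^\vee)$.

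Let $s=1$, and put $w'=c_1((V/W_1)^\vee)$. Pushing forward $\alpha_4^2+w'\alpha_4$ gives
\[Z_1=3\,(3w_1+w'+2\gamma_4).\]
Tensoring $V^\vee$ with a line bundle of class $\theta$ adds $2\theta$, $2\theta$, $-4\theta$ to $w_1$, $w'$, $\gamma_4$. So the class in parentheses is that of a line bundle on $\cU$. The value of $\varphi$ on it is $\frac13$.

Let $s=2$. Then $c_1((V/W_1)^\vee)=w_2$. Pushing forward $\alpha_2^2+\alpha_2\alpha_3+\alpha_3^2+w_2(\alpha_2+\alpha_3)$ gives
\[Z_1=7w_1+3w_2+4\gamma_2+5\gamma_3.\]
The automorphism $\iota$ fixes $\gamma_2$ and $\gamma_3$, and exchanges $w_1$ and $w_2$. So $\varphi(\gamma_j)=0$ and $\varphi(w_2)=-\varphi(w_1)$. It follows that $\varphi(w_1)=\frac14$.

Since $\cP_L$ is smooth, these line bundles extend to it. By Lemma \ref{lem:phi}, their orders modulo $\NL(L)$ are divisible by $3$ and by $4$ respectively. These orders are finite by Theorem \ref{thm:twelve}, which completes the proof.
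\end{proof}

\end{document}
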